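\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\cur}[1]{\llbracket#1\rrbracket}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cone}{\times\mspace{-15mu}\times}
\newcommand{\res}{\mathbin{\llcorner}}
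\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\arsinh}{arsinh}

\title[Boundary tangent cones in every dimension]{Uniqueness of tangent cones to boundary points of almost-minimizing currents in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an $m$-dimensional almost area minimizing current, of any codimension, has a unique tangent cone, approached at a power rate, at all boundary points outside a set of Hausdorff dimension at most $m-3$. The boundary may have arbitrary multiplicity, corners, cusps and conical singularities. For $m=2$ there are no exceptional points. An example with conical boundary shows that, for the power rate, the bound $m-3$ is optimal.
\end{abstract}
\maketitle

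\section{Introduction}

Given an $m$-dimensional integral current $T$ in $\R^{m+n}$, write $T_{x,r}$ for its image under $z\mapsto (z-x)/r$. If $T$ minimizes area, or almost does, and its boundary is reasonable, these blow-ups converge along subsequences $r_k\to0$ to area-minimizing cones. It is not known in general whether the limit can depend on the subsequence.

For $m=2$, White \cite{White} proved interior uniqueness by means of an epiperimetric inequality, and De Lellis, Spadaro and Spolaor \cite{DSS} extended his theorem to almost minimizers. Hirsch and Marini \cite{HM} proved uniqueness, with a power rate, at every point of a $C^{1,\alpha}$ boundary curve of multiplicity one. De Lellis, Nardulli and Steinbr\"uchel \cite{DNS} then allowed any multiplicity $Q$.

For $m\ge3$, minimizing hypersurfaces are regular at a $C^{1,\alpha}$ boundary of multiplicity one \cite{HS}. In higher codimension, the boundary results known to us concern special classes of points. Points of density $1/2$ are regular \cite{Allard,DS}. For minimizers with $C^2$ boundary, uniqueness holds at collapsed points \cite{DDHM} and at points of the least possible density $Q/2$ \cite{Fleschler}; the latter paper also describes a companion result at certain corners. In the interior, minimizers have a unique tangent cone at $\mathcal H^{m-2}$-almost every point \cite{DMS,KW}.

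Here we extend the theorem of Hirsch and Marini to every dimension, with no assumption on the density or on the tangent cones. We use their notion of almost minimality, and the flat distance
\[
\bd(T,S)=\inf\{\norm{R}(B_1)+\norm{P}(B_1)\colon T-S=R+\partial P\text{ in }B_1\},
\]
where $R$ and $P$ are integer rectifiable.

\begin{definition}\label{d:almost}
$T$ is \emph{almost minimizing at $x$} if there are $C_0,r_0,\alpha>0$ such that
\[
\norm{T}(B_r(x))\le(1+C_0r^{\alpha})\norm{T+\partial P}(B_r(x))
\]
whenever $0<r<r_0$ and $P$ is an integral $(m+1)$-current supported in $B_r(x)$. It is \emph{almost minimizing in $U$} if this holds at each $x\in U\cap\spt T$, with constants that may depend on $x$.
\end{definition}

\begin{theorem}\label{t:main}
Let $m\ge2$ and let $T$ be an $m$-dimensional integral current, almost minimizing in an open set $U\subset\R^{m+n}$. Assume that in $U$ the boundary $\partial T$ is an integer multiple of a $C^{1,\alpha}$ submanifold or, more generally, a locally finite integer combination of $C^{1,\alpha}$ embedded simplices. Then there is a set $\Sigma$ of Hausdorff dimension at most $m-3$, empty if $m=2$, with the following property. For every $x\in U\cap\spt(\partial T)\setminus\Sigma$ there are an area-minimizing cone $S$ and $C,\beta>0$ such that
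\[
\bd(T_{x,r},S)\le Cr^\beta\qquad\text{for all small }r.
\]
Moreover, $S$ is invariant under translations along an $(m-2)$-dimensional subspace.
\end{theorem}

The boundary has dimension $m-1$, so $\Sigma$ has codimension at least two in it. For $m=2$ we recover the uniqueness theorems of \cite{HM,DNS}, and we also cover every corner, cusp and junction of finitely many $C^{1,\alpha}$ arcs. By \cite[Section 6]{HM}, the theorem applies to minimizers in $C^2$ submanifolds and to semicalibrated currents with $C^{1,\alpha}$ boundary.

In fact no smoothness of the boundary is needed. It is enough that $\partial T$ has the property which we want to prove for $T$.

\begin{definition}\label{d:conical}
An integral current $Y$ is \emph{conical at $x$} if there are an integral cone $Y_x$ and $C_0,r_0,\alpha>0$ such that $\bd(Y_{x,r},Y_x)\le C_0r^\alpha$ for $0<r<r_0$. A point $x$ is \emph{admissible} for $T$ if $T$ is almost minimizing at $x$ and $\partial T$ is conical at $x$.
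\end{definition}

\begin{theorem}\label{t:general}
Let $m\ge 2$ and let $T$ be any $m$-dimensional integral current in $U$. There is a set $\Sigma$ of Hausdorff dimension at most $m-3$, empty if $m=2$, such that $T$ is conical at every admissible point $x\notin\Sigma$. The cone $T_x$ is area minimizing and invariant along an $(m-2)$-dimensional subspace.
\end{theorem}

The dimension bound in this statement cannot be lowered, even if its last sentence is dropped.

\begin{theorem}\label{t:sharp}
For every $m\ge3$ there is an area-minimizing $m$-current in a neighbourhood of $\R^{m-3}\times\{0\}$ in $\R^{m+1}$ which is not conical at any point of $\R^{m-3}\times\{0\}$, and whose boundary is the product of $\R^{m-3}$ with a cone over two circles.
\end{theorem}

In this example the tangent cone is unique, but it is approached more slowly than any power. We do not decide whether uniqueness itself can fail at points of $\Sigma$ when $m\geq 3$, nor whether slow convergence occurs for $m=3$ and a smooth boundary.

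In Section \ref{s:mono} we prove almost monotonicity at admissible points.

Section \ref{s:epi} contains the main estimate, which replaces the epiperimetric inequality: the distance of the density ratio from a discrete set is bounded \emph{linearly} by the failure of $T$ to be a cone with $m-2$ directions of invariance. The proof stretches $T$ around a single one-dimensional slice, a device related to the opening of Sobolev maps in \cite{BL}.

In Section \ref{s:final} we prove Theorems \ref{t:general} and \ref{t:main}. The use of the monotonicity formula at several points to control translation invariance goes back to Simon \cite{Simon93}. The counting of scales is that of Cheeger and Naber \cite{CN}, applied to the relative drop of the density excess.

Section \ref{s:curves} treats the slices. As in \cite{White,HM,DNS}, we split them into curves and use Fourier series. We parametrize by arclength, as in Hurwitz's proof of the isoperimetric inequality, and so need no Lipschitz approximation.

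In Section \ref{s:example} we prove Theorem \ref{t:sharp}. The mechanism is a non-integrable Jacobi field, as in Adams and Simon \cite{AS}.

Our notation follows \cite{Federer,Simon}. We put $N=m+n$, balls are open, and ``integral'' means locally integral. Cones have vertex $0$. Under an integral with respect to $\norm T$, the symbols $v^\top$ and $v^\perp$ denote the components of a vector $v$ tangent and normal to $T$.

\section{Almost monotonicity at admissible points}\label{s:mono}

It is convenient to work with additive errors.

\begin{definition}
An integral current $T$ with $\norm T(\Omega)<\infty$ is \emph{$\eta$-minimizing} in the open set $\Omega$ if $\norm T(\Omega)\le\norm{T+X}(\Omega)+\eta$ for every integral cycle $X$ with compact support in $\Omega$.
\end{definition}

This property passes to open subsets. If $T'-T$ is such a cycle, then $T'$ is $\eta'$-minimizing with
\begin{equation}\label{e:etaprime}
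\eta'=\eta+\norm{T'}(\Omega)-\norm T(\Omega)\ge0 .
\end{equation}
We will also use the following fact without comment. For any integer rectifiable $T,T'$, the integrals with respect to $\norm T$ and $\norm{T'}$ of a bounded function $g$ of the point and the tangent plane differ by at most $\sup\abs g\,\bM(T-T')$.

\begin{lemma}\label{l:closure}
Let $T_j$ be $\eta_j$-minimizing in $\Omega$, with bounded masses and the same boundary in $\Omega$. If $T_j\to T$ weakly and $\eta_j\to\eta$, then $T$ is $\eta$-minimizing in $\Omega$.
\end{lemma}

\begin{proof}
Let $X$ be a cycle as above. By \cite[Theorem 31.2]{Simon}, $T_j-T=R_j+\partial P_j$ near $\spt X$, where the masses of $R_j$ and $P_j$ tend to zero. By slicing we find a subsequence and an open neighbourhood $\Omega'\Subset\Omega$ of $\spt X$ such that $\partial(P_j\res\Omega')-(\partial P_j)\res\Omega'$ tends to zero in mass. Comparing $T_j$ with $T_j-\partial(P_j\res\Omega')+X$ gives
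\[
\norm{T_j}(\Omega')\le\norm{T+X}(\Omega')+\eta_j+o(1).
\]
The claim follows by lower semicontinuity of the mass.
\end{proof}

In the rest of this section $x$ is admissible, $\Gamma_x:=(\partial T)_x$, and $\alpha\le1$ is an exponent valid in both Definitions \ref{d:almost} and \ref{d:conical}. Constants may depend on $x$. We set
\[
\theta(x,r)=\frac{\norm T(B_r(x))}{r^m},\qquad
W(x,r)=\int_{B_r(x)}\frac{\abs{(z-x)^\perp}^2}{\abs{z-x}^{m+2}}\,d\norm T(z).
\]
The boundary cannot in general be straightened by a diffeomorphism, as it is in \cite{HM}. We add a current of small mass instead.

\begin{lemma}\label{l:straight}
For small $r$ there is an integral current $T^r$ in $B_1$ with $\partial T^r=\Gamma_x$ in $B_1$ and $\norm{T^r-T_{x,r}}(B_1)\le Cr^\alpha$. It is $Cr^\alpha(1+\theta(x,r))$-minimizing in $B_1$.
\end{lemma}

\begin{proof}
We have $\Gamma_x-\partial T_{x,r}=R+\partial P$ in $B_2$, where $R$ and $P$ have mass at most $Cr^\alpha$. Since $\Gamma_x$ is a limit of cycles, $\partial R=0$ in $B_2$. Choose $s\in(1,2)$ so that $Y=\partial(R\res B_s)$ is integral with $\bM(Y)\le Cr^\alpha$.

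For small $r$ we have $Y=\partial Y'$ with $\spt Y'\subset\partial B_s$ and $\bM(Y')\le Cr^\alpha$. Indeed $Y=0$ if $m=2$, and otherwise we use the isoperimetric inequality in the sphere. Put
\[
T^r=T_{x,r}+P+0\cone(R\res B_s-Y').
\]
This current has the first two properties. The last one follows from Definition \ref{d:almost}, because every cycle compactly supported in $B_1$ bounds its cone.
\end{proof}

\begin{proposition}\label{p:mono}
The limit $\theta(x)=\lim_{r\to0}\theta(x,r)$ exists and is finite, and for small $r$
\begin{equation}\label{e:mono}
W(x,r)\le2\big(\theta(x,r)-\theta(x)\big)+Cr^\alpha .
\end{equation}
\end{proposition}

\begin{proof}
Let $S=T^r$, $\eta=Cr^\alpha(1+\theta(x,r))$ and $d(z)=\abs z$. Since $\Gamma_x$ is a cone, $0\cone(\Gamma_x\res B_t)=0$. Hence, for a.e.\ $t<1$, the cone $0\cone\langle S,d,t\rangle$ has the same boundary as $S\res B_t$, and
\[
\norm S(B_t)\le\tfrac tm\bM(\langle S,d,t\rangle)+\eta .
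\]
For $s\in[\frac12,1]$, Fubini's theorem and the coarea formula give
\begin{align*}
\norm S(B_1)-\frac{\norm S(B_s)}{s^m}
&=\int_{B_1\setminus B_s}\frac{d\norm S}{\abs z^m}-m\int_s^1\frac{\norm S(B_t)}{t^{m+1}}\,dt\\
&\ge\int_{B_1\setminus B_s}\Big(1-\frac{\abs{z^\top}}{\abs z}\Big)\frac{d\norm S}{\abs z^m}-C\eta .
\end{align*}
Therefore, for $r/2\le s\le r$,
\[
\theta(x,r)-\theta(x,s)\ge\frac12\int_{B_r(x)\setminus B_s(x)}\frac{\abs{(z-x)^\perp}^2}{\abs{z-x}^{m+2}}\,d\norm T-Cr^\alpha(1+\theta(x,r)).
\]
Iterating over dyadic radii shows first that $\theta(x,\cdot)$ is bounded near $0$. It then gives the same inequality for all $s<r$, with error $Cr^\alpha$. Both claims follow.
\end{proof}

\begin{corollary}\label{c:decay}
If $W(x,r)\le Cr^{2\beta}$ for small $r$ and some $\beta\in(0,\alpha]$, then $T$ is conical at $x$ and $T_x$ is area minimizing.
\end{corollary}

\begin{proof}
For $\lambda\in[1,2]$ apply the homotopy formula in $B_1$ to $T^r$ and the map $(t,z)\mapsto tz$, $t\in[1,\lambda]$. The term coming from $\partial T^r=\Gamma_x$ vanishes, so
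\[
\bd(T_{x,r/\lambda},T_{x,r})\le C\int_{B_1}\abs{z^\perp}\,d\norm{T^r}+Cr^\alpha\le CW(x,r)^{1/2}+Cr^\alpha\le Cr^\beta .
\]
Summing over dyadic radii, we find that $T_{x,r}$ converges in $B_1$ to a current $S$, with $\bd(T_{x,r},S)\le Cr^\beta$. Since the whole family converges, it does so in $\R^N$ and $S$ is a cone. In $B_1$ the current $S$ is also the limit of $T^r$. So it is integral by the compactness theorem, and minimizing by Lemma \ref{l:closure}.
\end{proof}

\section{A substitute for the epiperimetric inequality}\label{s:epi}

Let $V$ be an $(m-2)$-dimensional subspace with orthonormal basis $e_1,\dots,e_{m-2}$. Write $z=(y,\xi)\in V\times V^\perp$ and let $\Sph$ be the unit sphere of $V^\perp$. In this section the boundary is
\begin{equation}\label{e:Gamma}
\Gamma=\cur V\times\sum_jq_j\cur{\R_+p_j},
\end{equation}
a finite, possibly empty, sum with distinct $p_j\in\Sph$, $q_j\in\Z\setminus\{0\}$ and $\sum q_j=0$. Put $q=\frac12\sum\abs{q_j}$. Let $\Lambda(\Gamma)$ be the set of all numbers
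\[
2\pi k+L_1+\dots+L_q,
\]
where $k\in\N\cup\{0\}$, and each $L_l\ge0$ satisfies $\cos L_l=p_i\cdot p_j$ for some $i\ne j$. Every bounded interval contains finitely many points of $\Lambda(\Gamma)$.

We use the map
\[
\bw(y,\xi)=(y,u)\in\R^{m-2}\times[0,\infty),\qquad u=\tfrac12\abs\xi^2 .
\]
Fix a smooth nonincreasing function $\varphi$, constant on $[0,\frac12]$ and zero on $[1,\infty)$. Define $g$ by $g(\bw(z))=\varphi(\abs z)$, and normalize $\varphi$ so that $\int g\,dy\,du=1$. Set $K=2m$.

\begin{proposition}\label{p:key}
Let $T$ be $\eta$-minimizing in $B_K$, with $\eta\le1$, $\partial T=\Gamma$ in $B_K$ and $\norm T(B_K)\le M$. Put
\[
\bE=\int_{B_K}\Big(\abs{z^\perp}^2+\sum_{i=1}^{m-2}\abs{e_i^\perp}^2\Big)\,d\norm T .
\]
Then
\[
\dist\Big(\int\varphi(\abs z)\,d\norm T,\ \Lambda(\Gamma)\Big)\le C\big(\bE+\sqrt\eta\big),
\]
where $C$ depends only on $m,n,M$ and the numbers $p_i\cdot p_j$.
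\end{proposition}

Denote balls of $\R^{m-1}$ by $B'$, and put
\[
w_*=(0,3),\quad \cB=w_*+(-2,2)^{m-1},\quad \Omega=\bw^{-1}(\cB),\quad\Omega_*=\bw^{-1}(B'_{1/4}(w_*)).
\]
Then $\Omega\subset B_K$, and $z\mapsto(w,\omega)=(\bw(z),\xi/\abs\xi)$ identifies $\Omega$ with $\cB\times\Sph$. We will reduce the proposition to the following special case, which is proved in Section \ref{s:curves}.

\begin{lemma}\label{l:cylinder}
Let $Z$ be an integral $1$-current in $\Sph$ with $\partial Z=\pm\sum q_j\delta_{p_j}$ and $\bM(Z)\le L_0$. Let $S_Z$ be the product of $\cur V$ with the infinite cone over $Z$. If $S_Z$ is $\eta$-minimizing in $\Omega_*$, then
\[
\dist(\bM(Z),\Lambda(\Gamma))\le C\eta,
\]
where $C$ depends only on $m,n,L_0$ and the numbers $p_i\cdot p_j$.
\end{lemma}

Let $T$ be an integral current of finite mass in $\Omega$, with boundary $\Gamma$ there. For a.e.\ $w\in\cB$, the radial projection $Z_w$ of the slice $\langle T,\bw,w\rangle$ to $\Sph$ is an integral $1$-current with $\partial Z_w=\pm\sum q_j\delta_{p_j}$. Put $\ell(w)=\bM(Z_w)$.

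Let $H_z=V\oplus\R\xi$, with orthonormal basis $h_1,\dots,h_{m-1}$, and set
\[
J=\abs{h_1^\top\wedge\dots\wedge h_{m-1}^\top}.
\]
Equivalently, $J$ is the norm of the component of $\vec T$ in $\Lambda_{m-1}H_z\wedge H_z^\perp$. The coarea factor of $\bw$ on $T$ is $\abs\xi J$, and the slice has mass $\abs\xi\,\ell$. Hence
\begin{equation}\label{e:coarea}
\bw_\sharp(J\norm T)=\ell\,dw,\qquad\bw_\sharp\norm T=\ell\,dw+\mu,\qquad\mu:=\bw_\sharp((1-J)\norm T).
\end{equation}
Moreover $J^2=\det(\delta_{ij}-h_i^\perp\cdot h_j^\perp)\ge1-\sum\abs{h_i^\perp}^2$. So, in the setting of Proposition \ref{p:key},
\begin{equation}\label{e:muE}
\mu(\cB)\le C\bE .
\end{equation}

The next lemma allows us to stretch the variable $w$ by an arbitrarily large factor.

\begin{lemma}\label{l:stretch}
Let $G$ be a smooth diffeomorphism of $\cB$, equal to the identity outside a compact set, and let $F=G^{-1}$. Let $T^G$ be the image of $T$ under $\hat F(w,\omega)=(F(w),\omega)$, and define $\ell^G,\mu^G$ accordingly. Then $T^G-T$ is a cycle with compact support in $\Omega$, and
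\[
\ell^G=\ell\circ G,\qquad\mu^G(\cB)\le C\int_\cB\det DF\,d\mu ,
\]
where $C$ depends only on $m$ and an upper bound for $\Lip G$.
\end{lemma}

\begin{proof}
The first claim holds because $\hat F_\sharp\Gamma=\Gamma$.

Let $\rho$ and $\rho'$ be the values of $\abs\xi$ at $z$ and at $\hat F(z)$. Both are bounded above and away from zero. The differential of $\hat F$ acts on $H_z^\perp$ as multiplication by $\rho'/\rho$, and on $H_z$ by the matrix
\[
A=\operatorname{diag}(1,\dots,1,1/\rho')\,DF\,\operatorname{diag}(1,\dots,1,\rho).
\]
It therefore preserves the orthogonal decomposition of $m$-vectors according to the number $j$ of factors in $H_z$. The component with $j=m-1$ is multiplied by $(\rho'/\rho)\det A=\det DF$. On the other components the operator norm is at most
\[
C\norm{\Lambda_jA}\le C\det A\,\norm{A^{-1}}^{m-1-j}\le C\det DF ,
\]
since $\norm{A^{-1}}\le C\Lip G$.

The first fact and \eqref{e:coarea} give $\ell^G\,dw=F_\sharp(\ell\det DF\,dw)$, that is, $\ell^G=\ell\circ G$. The second shows that the Jacobian $J_F$ of $\hat F$ on $T$ satisfies, for some $C\ge1$,
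\[
J_F-J\det DF\le\det DF\Big(\sqrt{J^2+C(1-J^2)}-J\Big)\le2C(1-J)\det DF .
\]
The integral of the left-hand side with respect to $\norm T$ is $\mu^G(\cB)$.
\end{proof}

\begin{lemma}\label{l:constancy}
If $T$ is $\eta$-minimizing in $\Omega$, and $f\in C_c^\infty(\cB)$ has integral zero, then
\[
\Big|\int f\ell\,dw\Big|\le C\norm f_{C^1}\big(\eta+\mu(\cB)\big).
\]
\end{lemma}

\begin{proof}
Integrating in one variable at a time, write $f=\sum_i\partial_if_i$ with $f_i\in C_c^\infty(\cB)$ and $\norm{f_i}_{C^1}\le C\norm f_{C^1}$. Let $F$ add $tf_i(w)$ to the $i$-th coordinate of $w$, where $\abs t\norm{f_i}_{C^1}=\frac12$. Then $\Lip F^{-1}\le2$, and $\det DF=1+t\partial_if_i$ exactly. By Lemma \ref{l:stretch}, with $G=F^{-1}$,
\[
-\eta\le\norm{T^G}(\Omega)-\norm T(\Omega)\le t\int\ell\,\partial_if_i\,dw+C\mu(\cB).
\]
Use both signs of $t$ and sum over $i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:key}]
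Put $\Delta=\eta+\mu(\cB)$. By \eqref{e:muE}, $\Delta\le\eta+C\bE$.

\emph{Step 1: moving away from the axis.} Fix $\psi\in C_c^\infty((2,4))$ with $\int\psi=1$, and set
\[
g_0(y,u)=\psi(u)\int_0^\infty g(y,t)\,dt,\qquad b(y,u)=\frac1{2u}\int_0^u(g-g_0)(y,t)\,dt .
\]
Then $g_0\in C_c^\infty(\cB)$ and $\int g_0=1$. The function $b$ is smooth up to $u=0$, and the vector field $X(z)=b(\bw(z))\,\xi$ is smooth with compact support in $B_K$.

For small $t$ the diffeomorphism $\mathrm{id}+tX$ preserves $\Gamma$. Hence
\[
-\eta\le t\int\dive_TX\,d\norm T+Ct^2 ,
\]
and so $\abs{\int\dive_TX\,d\norm T}\le C\sqrt\eta$. On the other hand $\nabla(b\circ\bw)=\sum b_{y_i}e_i+b_u\xi$, so
\[
\dive_TX=b\Big(2+\sum\abs{e_i^\perp}^2\Big)+2ub_u-\Big(\sum b_{y_i}e_i^\perp+b_u\xi^\perp\Big)\cdot\xi^\perp .
\]
Here $2b+2ub_u=g-g_0$, and $\xi^\perp=z^\perp-\sum y_ie_i^\perp$. With \eqref{e:coarea} and \eqref{e:muE} we obtain
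\begin{equation}\label{e:step1}
\Big|\int\varphi(\abs z)\,d\norm T-\int g_0\ell\,dw\Big|\le C(\bE+\sqrt\eta).
\end{equation}

\emph{Step 2: stretching around a random point.} Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,\frac12]$ and $\chi=1$ on $[1,\infty)$. For $\eps\in(0,1)$ and $a\in B'_{1/4}(w_*)$ put
\[
G_\eps(v)=\big(\eps+(1-\eps)\chi(\abs v)\big)v,\qquad G_{a,\eps}(w)=a+G_\eps(w-a).
\]
The maps $G_{a,\eps}$ are diffeomorphisms with uniformly bounded Lipschitz constants, equal to the identity outside $B'_{5/4}(w_*)$. Let $T_{(a,\eps)}=T^{G_{a,\eps}}$, and let $\mu_{a,\eps}$ be its measure $\mu$. By \eqref{e:etaprime} this current is $\eta_{a,\eps}$-minimizing in $\Omega$, where
\[
0\le\eta_{a,\eps}=\eta+\int_\cB(\ell\circ G_{a,\eps}-\ell)\,dw+\mu_{a,\eps}(\cB)-\mu(\cB).
\]

Fix a smooth probability density $\phi$ with compact support in $B'_{1/4}(w_*)$. The function $\det DG_\eps^{-1}$ equals $1$ outside $B_1'$ and has integral $\abs{B_1'}$ over $B_1'$. Therefore Lemma \ref{l:stretch} gives
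\[
\int\phi(a)\mu_{a,\eps}(\cB)\,da\le C\iint\phi(a)\det DG_\eps^{-1}(w-a)\,da\,d\mu(w)\le C\mu(\cB).
\]
Next, by Fubini's theorem,
\[
\int\phi(a)\int_\cB(\ell\circ G_{a,\eps}-\ell)\,dw\,da=\int f_\eps\ell\,dw,
\]
where
\[
f_\eps(w)=\int_{B_1'}\big(\phi(w-G_\eps(v))-\phi(w-v)\big)\,dv .
\]
The functions $f_\eps\in C_c^\infty(\cB)$ have integral zero and are bounded in $C^1$ independently of $\eps$. By Lemma \ref{l:constancy} we conclude that
\begin{equation}\label{e:average}
\int\phi(a)\big(\eta_{a,\eps}+\mu_{a,\eps}(\cB)\big)\,da\le C\Delta\qquad\text{for every }\eps .
\end{equation}

\emph{Step 3: passing to one slice.} The integrand in \eqref{e:average} is nonnegative. By Fatou's lemma we can choose $a\in B'_{1/4}(w_*)$ and a sequence $\eps\to0$ such that
\begin{equation}\label{e:good}
\limsup\big(\eta_{a,\eps}+\mu_{a,\eps}(\cB)\big)\le C\Delta .
\end{equation}
The possible choices of $a$ have positive measure, so we may also require that:
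\begin{itemize}
\item[(a)] $Z_a$ is integral, with $\partial Z_a=\pm\sum q_j\delta_{p_j}$;
\item[(b)] $a$ is a Lebesgue point of $\ell$, and of $w\mapsto Z_w(\zeta)$ for each $\zeta$ in a countable dense family of smooth $1$-forms on $\Sph$;
\item[(c)] $\bw_\sharp\norm T(B'_\eps(a))=O(\eps^{m-1})$.
\end{itemize}

In $\Omega_*$, the current $T_{(a,\eps)}$ is the image of $T$ under $(w,\omega)\mapsto(a+(w-a)/\eps,\omega)$. On a test form with $j<m-1$ differentials $dw_i$, its value is $O(\eps^{m-1-j})$ by (c). On a form $f(w)\,dw\wedge\zeta$, where $dw=dw_1\wedge\dots\wedge dw_{m-1}$, its value is
\[
\int f(w)Z_{a+\eps(w-a)}(\zeta)\,dw\longrightarrow Z_a(\zeta)\int f .
\]
The masses are bounded by \eqref{e:etaprime} and \eqref{e:good}. Hence $T_{(a,\eps)}\to\pm S_{Z_a}$ in $\Omega_*$. By Lemma \ref{l:closure}, $S_{Z_a}$ is $C\Delta$-minimizing in $\Omega_*$.

\emph{Step 4: the length of that slice.} Fix a smooth probability density $g_1$ with compact support in $\cB\setminus\overline{B'_{5/4}(w_*)}$. Apply Lemma \ref{l:constancy} to $T_{(a,\eps)}$ and $\phi-g_1$. By (b) and \eqref{e:good}, the limit $\eps\to0$ gives
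\[
\Big|\ell(a)-\int g_1\ell\Big|\le C\Delta .
\]
The same lemma, applied to $T$ and $g_0-g_1$, now gives $\abs{\ell(a)-\int g_0\ell}\le C\Delta$. In particular $\ell(a)\le C(M+1)$. Lemma \ref{l:cylinder} yields $\dist(\ell(a),\Lambda(\Gamma))\le C\Delta$. Together with \eqref{e:step1}, this proves the proposition.
\end{proof}

\section{Boundary tangent cones and proof of Theorems \ref{t:main} and \ref{t:general}}\label{s:final}

The \emph{spine} $\Sp(Y)$ of a cone $Y$ is the subspace of directions along which $Y$ is translation invariant.

\begin{lemma}\label{l:spine}
Let $Y$ be conical at $x$ and at $x'$, with the same constants $C_0,r_0,\alpha$. If $\abs{x-x'}\le r<r_0/2$ and $v=(x'-x)/r$, then
\[
\dist(v,\Sp(Y_x))\le Cr^\alpha,
\]
where $C$ depends only on $C_0,\alpha$ and $Y_x$.
\end{lemma}

\begin{proof}
Let $\mathcal L$ denote the Lie derivative. By homogeneity, $v\in\Sp(Y_x)$ if and only if $Y_x(\mathcal L_v\zeta)=0$ for all test forms $\zeta$ supported in $B_1$. These conditions are linear in $v$. So there are finitely many such forms $\zeta_j$ with
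\[
\dist(v,\Sp(Y_x))\le\sum_j\abs{Y_x(\mathcal L_v\zeta_j)}\qquad\text{for all }v\in\R^N .
\]
Let $Y'$ be the translate of $Y_{x'}$ with vertex $v$. Dilation invariance gives $Y_x(\mathcal L_z\zeta_j)=0$ and $Y'(\mathcal L_{z-v}\zeta_j)=0$. Hence
\[
Y_x(\mathcal L_v\zeta_j)=(Y'-Y_x)(\mathcal L_{z-v}\zeta_j).
\]
This is $O(r^\alpha)$, because both $Y_x$ and $Y'$ are at flat distance $O(r^\alpha)$ from $Y_{x,r}$ in $B_1\subset B_2(v)$.
\end{proof}

We call $(x_0,\dots,x_{m-2})$ a \emph{$(\tau,r)$-frame} if $\abs{x_i-x_j}\le r$ for all $i,j$ and
\[
\abs{(x_1-x_0)\wedge\dots\wedge(x_{m-2}-x_0)}\ge(\tau r)^{m-2}.
\]
The order of the points is irrelevant. When $m=2$, every point is a frame.

\begin{lemma}\label{l:cover}
For every $\delta\in(0,1)$ there are $\tau,\sigma\in(0,\frac12)$, depending only on $N$ and $\delta$, with the following property. Let $E_k\subset\R^N$ be sets such that, for all large $k$, $E_k$ contains no $(\tau,\tau^k)$-frame. Then the set of points $x$ with
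\[
\#\{1\le j\le k\colon x\notin E_j\}\le\sigma k\qquad\text{for infinitely many }k
\]
is empty if $m=2$, and has Hausdorff dimension at most $m-3+\delta$ if $m\ge3$.
\end{lemma}

\begin{proof}
If $m=2$, then $E_k$ is empty for large $k$. Let $m\ge3$ and let $j$ be large. A subset of $E_j$ of diameter at most $\tau^j$ lies within distance $\tau^{j+1}$ of an affine space of dimension $m-3$; otherwise we could choose a frame one point at a time. So it is a union of at most $C_N\tau^{-(m-3)}$ sets of diameter at most $\tau^{j+1}$. For an arbitrary set of diameter at most $\tau^j$, the corresponding number is $C_N\tau^{-N}$.

Fix a bounded set. Its points with $\#\{j\le k\colon x\notin E_j\}\le\sigma k$ fall into at most $2^k$ classes, according to the set $\{j\le k\colon x\notin E_j\}$. Subdividing each class successively, we cover these points by at most
\[
C(2C_N)^k\tau^{-(m-3)k-N\sigma k}
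\]
sets of diameter at most $\tau^k$. Choose $\sigma=\delta/(2N)$, and $\tau$ with $4C_N\tau^{\delta/2}\le1$. The sum of the $(m-3+\delta)$-th powers of the diameters is then at most $C2^{-k}$, which is summable in $k$.
\end{proof}

For $\kappa\in\N$ let $A_\kappa$ be the set of admissible points $x$ with $\overline{B_{1/\kappa}(x)}\subset U$ at which both definitions hold with $C_0=\kappa$ and $r_0=\alpha=1/\kappa$. Every admissible point lies in some $A_\kappa$. Put $K_1=K+1$ and
\[
I(x,r)=r^{-m-2}\int_{B_r(x)}\abs{(z-x)^\perp}^2\,d\norm T .
\]

\begin{proposition}\label{p:frame}
Given $\kappa$, $\tau>0$ and $x_0\in A_\kappa$, there is $L<\infty$ such that, for every $r<1/L$ and every $(\tau,r)$-frame $(x_0,\dots,x_{m-2})$ in $A_\kappa$,
\begin{equation}\label{e:frame}
W(x_0,r/2)\le L\Big(r^{\alpha/2}+\sum_{i=0}^{m-2}I(x_i,K_1r)\Big),\qquad\alpha=1/\kappa .
\end{equation}
\end{proposition}

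\begin{proof}
Constants may depend on $x_0,\kappa,\tau$, but not on $r$ or on the other points of the frame. Let $\Gamma=\Gamma_{x_0}$ and $v_i=(x_i-x_0)/r$. By Lemma \ref{l:spine}, applied to $\partial T$, the projection $v_i'$ of $v_i$ to $\Sp(\Gamma)$ satisfies $\abs{v_i-v_i'}\le Cr^\alpha$. For small $r$, the vectors $v_1',\dots,v'_{m-2}$ thus span an $(m-2)$-dimensional space $V\subset\Sp(\Gamma)$. Every unit vector of $V$ is a combination of them with bounded coefficients.

The cone $\Gamma$ is the product of $\cur V$ with a one-dimensional integral cone without boundary, so it has the form \eqref{e:Gamma}. The numbers $q$ and $p_i\cdot p_j$ do not depend on $V$. Indeed, either $V=\Sp(\Gamma)$, or $\Gamma$ is a multiple, possibly zero, of an $(m-1)$-plane. In particular $\Lambda=\Lambda(\Gamma)$ depends only on $x_0$.

Let $S$ be the current $T^{Kr}$ of Lemma \ref{l:straight} at $x_0$, dilated by the factor $K$. In $B_K$ it has bounded mass and boundary $\Gamma$, it is $Cr^\alpha$-minimizing, and it differs from $T_{x_0,r}$ by mass at most $Cr^\alpha$. Since $\abs{v_i^\perp}\le\abs{z^\perp}+\abs{(z-v_i)^\perp}$, its excess satisfies
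\[
\bE\le Cr^\alpha+C\sum_{i=0}^{m-2}I(x_i,K_1r).
\]
Consider
\[
\Phi(r):=\int\varphi(\abs z)\,d\norm{T_{x_0,r}}=\int_{1/2}^1-\varphi'(t)\,t^m\,\theta(x_0,tr)\,dt .
\]
Proposition \ref{p:key} gives
\[
\dist(\Phi(r),\Lambda)\le Cr^{\alpha/2}+C\sum_iI(x_i,K_1r).
\]

By Proposition \ref{p:mono}, $\Phi(r)$ has a limit $\Phi_0$ as $r\to0$. For small $r$ we have $\abs{\Phi(r)-\Phi_0}\le\dist(\Phi(r),\Lambda)$. This is clear if $\Phi_0\notin\Lambda$, and if $\Phi_0\in\Lambda$ it holds because $\Phi_0$ is isolated in $\Lambda$. Finally, averaging \eqref{e:mono} over the radii $tr$ gives
\[
W(x_0,r/2)\le C(\Phi(r)-\Phi_0)+Cr^\alpha .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:general}]
Fix $\delta\in(0,1)$ and take $\tau,\sigma$ from Lemma \ref{l:cover}. For $\kappa,L\in\N$ let $A$ be the set of $x_0\in A_\kappa$ for which Proposition \ref{p:frame} holds with the constant $L$. Countably many such sets cover the admissible points. Fix one of them, and put
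\[
\widetilde W(x,r)=W(x,r)+r^{\alpha/2}.
\]
For $x\in A$ and $0<r\le1/\kappa$ this is finite, positive and increasing in $r$.

\emph{Step 1: points where the excess hardly drops contain no frame.} Let $\eps\in(0,\frac12)$. For large $k$ and $r=\tau^k$ put
\[
E_k=\{x\in A\colon\widetilde W(x,\eps r)\ge(1-\eps)\widetilde W(x,K_1r)\},
\]
and let $E_k=\emptyset$ for the remaining $k$. We have
\begin{align*}
I(x,K_1r)&\le W(x,K_1r)-W(x,\eps r)+\eps^{m+2}W(x,\eps r),\\
r^{\alpha/2}&\le(K_1^{\alpha/2}-1)^{-1}\big((K_1r)^{\alpha/2}-(\eps r)^{\alpha/2}\big).
\end{align*}
Hence, for $x\in E_k$,
\[
I(x,K_1r)+r^{\alpha/2}\le C\eps\,\widetilde W(x,K_1r),\qquad C=C(m,\kappa).
\]
Suppose that $E_k$ contains a $(\tau,r)$-frame. Order it so that $\widetilde W(x_i,K_1r)$ is largest for $i=0$. Then \eqref{e:frame} gives
\[
(1-\eps)\widetilde W(x_0,K_1r)\le\widetilde W(x_0,r/2)\le CL\eps\,\widetilde W(x_0,K_1r).
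\]
We fix $\eps=\eps(m,\kappa,L)$ so small that this is impossible.

\emph{Step 2: decay.} By Lemma \ref{l:cover}, apart from a set of dimension at most $m-3+\delta$, empty if $m=2$, each $x\in A$ satisfies
\[
\#\{j\le k\colon x\notin E_j\}>\sigma k\qquad\text{for all large }k.
\]
Choose $p\in\N$ with $K_1\tau^p\le\eps$. At least $\sigma k/p$ of these indices $j$ are congruent modulo $p$, and the corresponding intervals $[\eps\tau^j,K_1\tau^j]$ do not overlap. Except for boundedly many $j$, the function $\widetilde W(x,\cdot)$ drops by the factor $1-\eps$ across each of them. Thus
\[
\widetilde W(x,\eps\tau^k)\le C(1-\eps)^{\sigma k/p}.
\]
So $W(x,r)$ decays like a power of $r$. By Corollary \ref{c:decay}, $T$ is conical at $x$ and $T_x$ is minimizing.

Let $\Sigma_1$ be the set of admissible points at which this conclusion fails. Taking the union over $\kappa$ and $L$, and then letting $\delta\to0$, we find that $\Sigma_1$ has dimension at most $m-3$. It is empty if $m=2$.

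\emph{Step 3: the spine.} Let $\Sigma_2$ be the set of points where $T$ is conical and $\dim\Sp(T_x)\le m-3$. It is empty if $m=2$. In general it is a countable union of sets $E$ on which the constants of Definition \ref{d:conical} and Lemma \ref{l:spine}, for $Y=T$, are uniform. By that lemma, for each $\tau$ such a set contains no $(\tau,r)$-frame with $r$ small. Lemma \ref{l:cover}, with $E_k=E$, gives $\dim E\le m-3$. The set $\Sigma=\Sigma_1\cup\Sigma_2$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
It suffices to check that $\partial T$ is conical at every point. A finite sum of currents conical at $x$ is conical at $x$. So consider $f_\sharp\cur D$, where $f$ is a $C^{1,\alpha}$ embedding of a simplex $D$, and let $x=f(p)$. The case of a submanifold is the one where $p$ is an interior point of $D$.

In any fixed ball, $(D-p)/r$ coincides for small $r$ with the tangent cone of $D$ at $p$. On this set the map $v\mapsto(f(p+rv)-x)/r$ differs from the injective linear map $Df(p)$ by $O(r^\alpha)$ in $C^1$. The homotopy formula for the affine homotopy between the two maps gives the estimate in Definition \ref{d:conical}.
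\end{proof}

\section{Lengths of spherical curves}\label{s:curves}

In this section we prove Lemma \ref{l:cylinder}. Let $c\colon[0,L]\to\Sph$ be a Lipschitz curve with $\abs{c'}=1$ a.e.\ and $0<L\le L_0$. We assume that $c$ is either closed, or an arc with distinct endpoints $p=c(0)$ and $p'=c(L)$. Let $\mathcal V$ be the space of $H^1$ maps $[0,L]\to V^\perp$ which are periodic in the first case, and vanish at the endpoints in the second. Define
\[
\cJ(f,v)=\int_0^L(f'\cdot v'-f\cdot v),\qquad\be(c)=\sup\{\cJ(c,v)^2\colon v\in\mathcal V,\ \norm v_{H^1}\le1\}.
\]
Since $\abs c=\abs{c'}=1$, we have $\cJ(c,c)=0$.

\begin{lemma}\label{l:curve}
If $c$ is closed, then $\dist(L,2\pi\Z)\le C(L_0)\,\be(c)$. If $c$ is an arc, then
\[
\dist\big(L,\{t\ge0\colon\cos t=p\cdot p'\}\big)\le C(L_0,p\cdot p')\,\be(c).
\]
\end{lemma}

\begin{proof}
Given $f\in\mathcal V$, expand it in eigenfunctions of $-d^2/ds^2$. The frequencies are $\lambda_k=2\pi k/L$, $k\ge0$, in the closed case, and $\lambda_k=\pi k/L$, $k\ge1$, for arcs. Let $a_k$ be the squared $L^2$ norm of the $k$-th component. If $\cJ(f,\cdot)=\cJ(c,\cdot)$ on $\mathcal V$, then
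\begin{equation}\label{e:fourier}
\cJ(f,f)=\sum_k(\lambda_k^2-1)a_k,\qquad\be(c)=\sum_k\frac{(\lambda_k^2-1)^2}{\lambda_k^2+1}\,a_k .
\end{equation}
We will use the inequality
\begin{equation}\label{e:gap}
\frac{\lambda^2+1}{\abs{\lambda^2-1}}\le1+\frac2{\abs{\lambda-1}}\qquad(\lambda\ge0,\ \lambda\ne1).
\end{equation}

\emph{Closed curves.} Take $f=c$, so that $\sum a_k=L$ and $\sum(\lambda_k^2-1)a_k=0$. If $L\le\pi$, each $\lambda_k$ is zero or at least $2$, and \eqref{e:fourier} gives $L\le\be(c)$.

Otherwise let $k_0\ge1$ be an integer nearest to $L/2\pi$. Then $\lambda_{k_0}\le2$, and $\abs{\lambda_k-1}\ge\pi/L_0$ for $k\ne k_0$. By \eqref{e:gap}, $\sum_{k\ne k_0}(\lambda_k^2+1)a_k\le C\be(c)$. It follows that $\abs{\lambda_{k_0}^2-1}a_{k_0}\le C\be(c)$ as well, and
\[
\abs{L-2\pi k_0}=L\abs{\lambda_{k_0}-1}\le\abs{\lambda_{k_0}^2-1}\sum_ka_k\le C\be(c).
\]

\emph{Arcs.} We first show that
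\begin{equation}\label{e:cos}
\abs{\cos L-p\cdot p'}\le C(L_0)\,\be(c).
\end{equation}
If $\sin L=0$, testing with $v(s)=e\sin s$ for constant vectors $e$ gives $\abs{p'\cos L-p}^2\le L\be(c)$, which implies \eqref{e:cos}. If $\sin L\ne0$, put
\[
h(s)=\frac{p\sin(L-s)+p'\sin s}{\sin L},\qquad f=c-h\in\mathcal V .
\]
Since $h''+h=0$, we have $\cJ(h,\cdot)=0$ on $\mathcal V$ and $\cJ(h,h)=[h\cdot h']_0^L$. So \eqref{e:fourier} applies, and $\cJ(c,c)=0$ becomes
\begin{equation}\label{e:identity}
2\,\frac{\cos L-p\cdot p'}{\sin L}+\sum_k(\lambda_k^2-1)a_k=0 .
\end{equation}
Now $\abs{\lambda_k-1}\ge\abs{\sin L}/L_0$ for all $k$. By \eqref{e:gap}, the sum in \eqref{e:identity} has modulus at most $C\be(c)/\abs{\sin L}$. This proves \eqref{e:cos}.

If $p'\ne-p$, the zeros of $\cos t-p\cdot p'$ are simple, and \eqref{e:cos} proves the lemma. Let $p'=-p$. By \eqref{e:cos} we may assume that $0<\abs{L-k_0\pi}\le1$ for some odd $k_0$. The first term in \eqref{e:identity} is then $2\tan\frac{k_0\pi-L}2$, and it has the same sign as $\lambda_{k_0}^2-1$. For $k\ne k_0$ we have $\abs{\lambda_k-1}\ge1/L_0$. Therefore
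\[
\abs{L-k_0\pi}\le\sum_{k\ne k_0}\abs{\lambda_k^2-1}a_k\le C\be(c).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:cylinder}]
By \cite[4.2.25]{Federer}, $Z$ is a countable sum of simple oriented curves $c_i$, with no cancellation of mass or of boundary. Their lengths $L_i$ add up to $\bM(Z)$. Exactly $q$ of them are arcs, each joining two distinct points $p_j$, and the others are closed. By Lemma \ref{l:curve} it suffices to prove
\begin{equation}\label{e:sum}
\sum_i\be(c_i)\le C\eta .
\end{equation}

Let $c$ be one of the curves. Let $v\in\mathcal V$ represent $\cJ(c,\cdot)$ in the $H^1$ scalar product, so that
\[
\cJ(c,v)=\norm v_{H^1}^2=\be(c).
\]
The function $h=c-v$ solves $-h''+h=2c$, and it is periodic or agrees with $c$ at the endpoints. The maximum principle gives $\abs h\le2$, hence $\abs{h''}\le4$. The mean of $h'$ has norm at most $1$. Thus $\abs v+\abs{v'}\le C(L_0)$.

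Fix a smooth function $\chi(y,\rho)\ge0$, not identically zero, with compact support in $\{\rho>0\colon(y,\rho^2/2)\in B'_{1/4}(w_*)\}$. Consider
\[
\Psi_t(y,\rho,s)=\big(y,\ \rho\,c(s)-t\chi(y,\rho)v(s)\big).
\]
The map $\Psi_0$ parametrizes the part of $S_Z$ generated by $c$. For $0<t\le t_0(m,L_0)$, replacing $\Psi_0$ by $\Psi_t$ changes $S_Z$ by an integral cycle with compact support in $\Omega_*$.

Give the domain the metric $dy^2+d\rho^2+\rho^2ds^2$. Then $D\Psi_0$ is a linear isometry almost everywhere. By the arithmetic--geometric mean inequality, the Jacobian of $\Psi_t$ is at most
\[
\Big(\frac{\abs{D\Psi_t}^2}m\Big)^{m/2}\le1-t\Big(\chi_\rho\,c\cdot v+\frac\chi\rho\,c'\cdot v'\Big)+Ct^2(\abs v^2+\abs{v'}^2)
\]
on the support of $\chi$. Integrate against $\rho\,dy\,d\rho\,ds$, and integrate by parts in $\rho$. The area changes by at most
\[
-t\,\cJ(c,v)\int\chi\,dy\,d\rho+Ct^2\norm v^2_{H^1}\le-c_0\,\be(c),
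\]
for a suitable $t$ and some $c_0>0$, both depending only on $m$ and $L_0$.

The mass of $S_Z$ is the sum of the masses of the parts generated by the $c_i$. We may therefore make this replacement for any finite number of curves at once, and the gains add up. Since $S_Z$ is $\eta$-minimizing, \eqref{e:sum} follows.
\end{proof}

\section{Optimality of the dimension bound}\label{s:example}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
We construct a minimal graph over a cone in $\R^3$. Write $x=(x',x_3)$, $\rho=\abs{x'}$ and $t=x_3/\rho$.

\emph{Step 1: a degenerate homogeneous solution.} The function $\rho\,\phi(t)$ solves the minimal surface equation if and only if
\begin{equation}\label{e:ode}
(1+t^2)\phi''-t\phi'+\phi=\frac{(t\phi-(1+t^2)\phi')^2}{1+(\phi-t\phi')^2+\phi'^2}\,\phi'' .
\end{equation}
For small $b$, let $\phi_b$ be the even solution on $[-2,2]$ with $\phi_b(0)=b$. Then $\phi_0=0$, and
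\[
\psi:=\partial_b\phi_b|_{b=0}=\sqrt{1+t^2}-t\arsinh t .
\]
We have $\psi''<0$, and $\psi$ has a simple zero $t_0\in(1,2)$. The first positive zero $\sigma(b)$ of $\partial_b\phi_b$ is therefore continuous for small $b$, with $\sigma(0)=t_0$.

For small $b>0$ the right-hand side of \eqref{e:ode} is nonpositive, and it is negative near $t_0$. Multiplying by $(1+t^2)^{-3/2}\psi$ and integrating over $(0,t_0)$ gives $-\psi'(t_0)\phi_b(t_0)<0$, that is, $\phi_b(t_0)<0$. So there are arbitrarily small $b>0$ with $\sigma(b)<t_0$. Let $t_1$ be such a value of $\sigma$, and let $b_*$ be the least positive number with $\sigma(b_*)=t_1$. Then $b_*$ is as small as we wish, and
\begin{equation}\label{e:ordered}
\partial_b\phi_b>0\quad\text{on }[-t_1,t_1]\quad\text{for }0\le b<b_* .
\end{equation}
On the cone $\mathcal K=\{\abs{x_3}<t_1\rho\}$ put
\[
u_*=\rho\,\phi_{b_*}(t),\qquad h=\rho\,\partial_b\phi_b|_{b=b_*}(t).
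\]
By \eqref{e:ordered}, $u_*>0$ on $\overline{\mathcal K}\setminus\{0\}$. The function $h$ solves the linearized equation at $u_*$, is positive in $\mathcal K$ and vanishes on $\partial\mathcal K$. Also $\abs{Dh}\ge c>0$, because a nontrivial solution of a linear second order ODE has no double zeros.

\emph{Step 2: a nearby solution.} Let $f$ be a smooth, radial, uniformly convex function on $\R^3$, with bounded Hessian, equal to $\sqrt{1+\abs p^2}$ for $\abs p\le1$. Choose $\eps_0>0$ with $u_*-\eps_0h\ge0$. Let $u$ minimize $\int_{\mathcal K\cap B_1}f(Du)$ with boundary values $u_*-\eps_0h$. By uniqueness $u$ is axially symmetric and even in $x_3$, and by comparison $0\le u\le u_*$.

The equation $\dive Df(Du)=0$ is uniformly elliptic. On a fixed annulus, the functions $u(rx)/(b_*r)$ are bounded and have smooth, uniformly controlled values on $\partial\mathcal K$. They solve equations with the same ellipticity constants. The boundary $C^{1,\gamma}$ estimate for such equations \cite{GG} thus gives
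\[
\abs{Du}\le Cb_*\quad\text{in }\mathcal K\cap B_{1/2},
\]
with $C$ independent of $b_*$. It also shows that the rescalings $u(rx)/r$ are precompact in $C^1_{\rm loc}(\overline{\mathcal K}\setminus\{0\})$. We take $b_*$ small, so that $u$ solves the minimal surface equation in $\mathcal K\cap B_{1/2}$.

Let $T$ be the graph of $u$, as a current in $U=\{\abs{x'}<1/8\}\subset\R^4$. Its boundary is the graph of $u_*$ over $\partial\mathcal K$, which is a cone over two circles.

\emph{Step 3: minimality.} Put $X=-Du/\sqrt{1+\abs{Du}^2}$ on $\mathcal K\cap\{\abs{x'}<1/8\}$. Extend it to the two regions $\{\pm x_3>t_1\rho\}$ by fields $g^\pm(x')e_3$, chosen so that the normal component is continuous across $\partial\mathcal K$. Then $\abs X\le Cb_*<1$, and $\dive X=0$ in the sense of distributions.

The field $(X,\sqrt{1-\abs X^2})$, independent of $x_4$, is a divergence-free unit field in $U$. It is continuous near $\norm T$-a.e.\ point, and there it equals the unit normal of $T$. Mollifying it and applying the usual calibration argument shows that $T$ is area minimizing in $U$.

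\emph{Step 4: slow convergence.} By Proposition \ref{p:mono}, $W(0,r)\to0$. So every limit of the rescalings $u(rx)/r$ is homogeneous of degree one. By symmetry it equals $\rho\,\phi_b(t)$ for some $b\in[0,b_*]$. Its boundary values and \eqref{e:ordered} force $b=b_*$. Thus the only tangent cone of $T$ at $0$ is the graph $S$ of $u_*$.

Fix $p\in(1,2)$ and let $w=u_*-\eps h^p$. We use the linearized equation for $h$ and the bound $\abs{D^2u_*}+\abs{D^2h}\le C/\abs x$. In $\mathcal K\cap B_1$ they give
\[
f_{ij}(Dw)w_{ij}=-\eps p(p-1)h^{p-2}f_{ij}(Dw)h_ih_j+O\big(\eps^2h^{2p-2}/\abs x\big).
\]
Since $\abs{Dh}\ge c$ and $h^p\le C\abs x$, this is negative for small $\eps=\eps(p)>0$. For small $\eps$ we also have $w\ge u$ on the boundary of $\mathcal K\cap B_1$. By comparison, $u\le u_*-\eps h^p$.

Let $\chi\ge0$ be a nonzero test function in $\mathcal K\cap B_{1/2}$. Test $S-T_{0,r}$ with the form $\chi(x)\,x_4\,dx_1\wedge dx_2\wedge dx_3$, cut off in $x_4$ away from the graphs. We obtain
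\[
C\,\bd(T_{0,r},S)\ge\int\chi(x)\Big(u_*(x)-\frac{u(rx)}r\Big)\,dx\ge\eps\,r^{p-1}\int\chi h^p .
\]
As $p>1$ is arbitrarily close to $1$, the current $T$ is not conical at $0$.

For $m>3$ take $\cur{\R^{m-3}}\times T$. It is minimizing by the same calibration. The same test form, multiplied by a test form of top degree on $\R^{m-3}$, shows that it is not conical at any point of $\R^{m-3}\times\{0\}$.
\end{proof}

\end{document}
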